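\documentclass{amsproc}
\usepackage{amssymb,amsthm,amsmath,chngcntr}
\usepackage[hidelinks]{hyperref}

\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{construction}[equation]{Construction}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\GL}{\operatorname{GL}}
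\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[Large and repeated Hodge--Tate weights]{Reductions of crystalline representations with large and repeated Hodge--Tate weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q_p$ be finite and let $p$ be large. We decide which semi-simple $\rb\colon G_K\to\GL_n(\overline{\F}_p)$ have a crystalline lift with given Hodge--Tate weights, outside an explicit neighbourhood of the affine root hyperplanes not passing through the origin. The answer is the non-vanishing of certain Littlewood--Richardson coefficients. The weights may be repeated and much larger than $p$, and $\rb$ need not be generic, or even multiplicity free. An example shows that the criterion fails near the excluded hyperplanes. The main tool is a bound, independent of the weights, on the overconvergence of a crystalline representation.
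\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K/\Q_p$ be a finite extension with residue field $k$ and ramification index $e$, and let $\rho\colon G_K\to\GL_n(\overline{\Z}_p)$ be crystalline with Hodge--Tate weights $\mu$. When $e=1$ and the weights differ by at most $p$, Bartlett \cite[Theorem 1]{Bar} shows that $\mu$ is an inertial weight of $\rb$, extending \cite{GLS,Wang}. For $e=1$ and arbitrary $\mu$, Bhatt--Gee--Kisin \cite{BGK} show that $\rb$ has an inertial weight $\lambda$ with $\lambda\uparrow\mu$, where $\uparrow$ is the strong linkage order. They point out that this condition is not sufficient. Our aim is a condition which is both necessary and sufficient.

Let $\tau$ run over the embeddings $k\to\overline{\F}_p$ and put $\tau'=\tau\circ\varphi$. Let $\kappa$ run over the embeddings $K\to\overline{\Q}_p$, and write $\kappa\mid\tau$ if $\kappa$ induces $\tau$. The restriction of $\rb^{\mathrm{ss}}$ to inertia is described by its \emph{exponents}, which are multisets $\Xi_\tau$ of $n$ elements of $\Z_{(p)}/\Z$ (Definition~\ref{exponents}). A \emph{lift of the exponents} is a tuple $a=(a_\tau)$ in which $a_\tau=(a_{\tau,1}\le\dots\le a_{\tau,n})\in\Z_{(p)}^n$ reduces to $\Xi_\tau$. The inertial weights mentioned above are differences $pa_{\tau'}-a_\tau$, formed after reordering the entries.

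For $\nu\in\Z^n$ let $V(\nu)$ be the irreducible representation of $\GL_n(\mathbb{C})$ with extremal weight $\nu$. Write $\mu=(\mu_\kappa)$ with $\mu_\kappa=(\mu_{\kappa,1}\le\dots\le\mu_{\kappa,n})$. Our condition is
\begin{equation}\tag{$\mathrm{LR}_\tau$}
V(\fl{pa_{\tau'}+t})\subset V(\fl{a_\tau+t})\otimes\bigotimes_{\kappa\mid\tau}V(\mu_\kappa)\qquad\text{for all }t\in\mathbb{R},
\end{equation}
where $t$ is added to each entry and the floor is taken entrywise. Up to twist, at most $n$ different inclusions occur here.

The cyclotomic character has weight $-1$. After a twist we can suppose that all $\mu_{\kappa,i}$ lie in $[0,h]$. Choose an integer $\ell\ge1$ with $h\le p^\ell$. \emph{Throughout the paper we set}
\[
g=50n^3e\ell\qquad\text{\emph{and assume}}\qquad p>2ng .
\]
We say that $a_\tau$ is \emph{far from the walls} if
\[
|a_{\tau,i}-a_{\tau,j}-m|\ge g/p\qquad\text{for all $i,j$ and all \emph{non-zero} }m\in\Z.
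\]
The entries of $a_\tau$ are allowed to be close to each other, or equal.

\begin{theoremA}\label{thmA}
Let $\rho$ be crystalline with Hodge--Tate weights $\mu$. Then the exponents of $\rb$ have a lift $a$ with the following properties.
\begin{enumerate}
\item For all $\tau$ we have $p\sum_i a_{\tau',i}=\sum_i a_{\tau,i}+\sum_{\kappa\mid\tau}\sum_i\mu_{\kappa,i}$, and $pa_{\tau',i}\ge\mu_{\kappa,i}-2ng$ for all $i$ and all $\kappa\mid\tau$.
\item Condition $(\mathrm{LR}_\tau)$ holds whenever $a_\tau$ and $a_{\tau'}$ are far from the walls.
\end{enumerate}
\end{theoremA}

\begin{theoremA}\label{thmB}
Let $\rb$ be semi-simple. Suppose that its exponents have a lift $a$ such that, for every $\tau$, $a_\tau$ is far from the walls and $(\mathrm{LR}_\tau)$ holds. Then $\rb$ has a crystalline lift with Hodge--Tate weights $\mu$.
\end{theoremA}

The walls can be avoided by a hypothesis on $\mu$ alone, or by one on $\rb$ alone.

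\begin{corollaryA}\label{corC}
Let $\rb$ be semi-simple, and assume one of the following.
\begin{enumerate}
\item $e=1$, and every $\mu_{\kappa,i}-\mu_{\kappa,j}$ is at distance at least $3n^2g+nh/(p-1)$ from the non-zero multiples of $p$.
\item For every $\tau$, the $n$ elements of $\Xi_\tau$ are at mutual distance at least $g/p$ in $\mathbb{R}/\Z$.
\end{enumerate}
Then $\rb$ has a crystalline lift with Hodge--Tate weights $\mu$ if and only if some lift of its exponents satisfies $(\mathrm{LR}_\tau)$ for all $\tau$.
\end{corollaryA}

In case (1) this is the complete list of semi-simple reductions in weight $\mu$. For fixed $n$ and $[K:\Q_p]$ it covers almost all weights of size $o(p^2)$, with any prescribed pattern of repetitions. Case (2) allows ramified $K$ and much larger weights. Neither case asks that $\mu$ be regular. This matters because the conjectural description of reductions in \cite[\S1]{BGK} goes through the Breuil--M\'ezard conjecture, and so concerns only regular weights. Local models for crystalline deformation rings have been constructed in \cite{Bar2,PY} for weights up to about $p/e$, and for generic tame types in \cite{LLHLM}. The modifications along constant flags used below also appear in \cite{Bar2,PY,BGK}.

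One would like to have the equivalence in Corollary~\ref{corC} with no hypothesis. That statement is false: Proposition~\ref{wallexample} gives a two-dimensional $\rb$ which satisfies the criterion but has no lift. The example has repeated weights. We do not know whether the equivalence holds near the walls for regular weights, nor whether the criterion is always necessary. In particular our theorems do not contain those of \cite{Bar,BGK}, which hold near the walls and for all $p$.

Bhatt--Gee--Kisin conjecture that their condition is sufficient for regular weights whose consecutive gaps are at most $p$. We deduce from Corollary~\ref{corC} that regularity cannot be dropped from this conjecture, even for $K=\Q_p$ (Proposition~\ref{BGKexample}).

The paper is organised as follows. Section~\ref{secexp} defines the exponents. In Section~\ref{secfil} we show that $(\mathrm{LR}_\tau)$ is equivalent to the existence of a Fuchsian connection on $\mathbb{P}^1$ with trivial monodromy and prescribed local exponents, and that this connection can be chosen $p$-integral. Section~\ref{secBK} constructs a basis of the \'etale $\varphi$-module of $\rho$ which converges on a large annulus, with bounds independent of $\mu$. In Section~\ref{sechor} we show that, in this basis, the elements of $D_{\mathrm{crys}}(\rho)$ are close to monomials. This produces vector bundles on $\mathbb{P}^1$ without cohomology, and Theorem~\ref{thmA} follows in Section~\ref{secmain}. There we also glue integral Fuchsian connections along Frobenius to prove Theorem~\ref{thmB}, and give the two examples.

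\subsection{Notation}
Let $v$ be the valuation with $v(p)=1$. The coefficient field $E$ is a finite extension of $\Q_p$, enlarged when necessary, with ring of integers $\cO$, maximal ideal $\fm$ and residue field $\F$. Fix a uniformiser $\pi\in K$ and compatible $p$-power roots of $\pi$, generating $K_\infty$. Put $\pi_\kappa=\kappa(\pi)$ and
\[
P=p/e,\qquad \delta=g/p .
\]
Our assumption on $p$ gives $P>100n^4$ and $n\delta<1/2$. For a series $f=\sum c_mu^m$ with scalar, vector or matrix coefficients, $w_r(f)=\min(v(c_m)+rm)$ is its Gauss valuation on the circle $v(u)=r$. We put $\partial=u\,d/du$. The $p$-adic completion of $\cO[[u]][1/u]$ is $\cO_{\cE}$, and $\varphi$ acts on it $\cO$-linearly by $u\mapsto u^p$. All functors are covariant, as in \cite{Bar}.

\section{Inertial exponents}\label{secexp}

\subsection{Tame characters}
\begin{definition}\label{exponents}
Extend $\tau$ to $\theta\colon\overline{k}\to\overline{\F}_p$. For $\xi\in\Z_{(p)}/\Z$ let $\omega_\theta^{\xi}$ be the character of inertia which sends $\sigma$ to the image under $\theta$ of the residue of $\sigma(\pi^\xi)/\pi^\xi$. Define the multiset $\Xi_\tau$ by
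\[
\rb^{\mathrm{ss}}|_{I_K}\cong\bigoplus_{\xi\in\Xi_\tau}\omega_\theta^{-\xi}.
\]
\end{definition}
Since the left side extends to $G_K$, this does not depend on $\theta$. We have $p\,\Xi_{\tau'}=\Xi_\tau$, and every system of multisets with this property comes from a semi-simple $\rb$.

\subsection{Series with fractional exponents}
\begin{notation}\label{VU}
Let $U=\bigoplus U_\xi$ be a free module of rank $n$ graded by $\Z_{(p)}/\Z$. Write $\cV(U)$ for the module of series $\sum_{m\in\Z_{(p)}}c_mu^m$ with $c_m\in U_{m\bmod\Z}$. It is free of rank $n$ over whichever ring of functions of $u$ is being considered. Its endomorphisms, which we call matrices, are the series $\sum A_mu^m$ with $A_m\in\operatorname{End}(U)$ of degree $m$. The \emph{exponents} of a series are the $m$ which occur in it.
\end{notation}

Let $\rb$ be semi-simple and let $U_\tau$ be a graded free $\cO$-module whose multiset of degrees is $\Xi_\tau$. Put $\cV_\tau=\cV(U_\tau)$.

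\begin{lemma}\label{modp}
There are isomorphisms $\iota\colon U_{\tau'}\to U_\tau$, multiplying degrees by $p$, such that the \'etale $\varphi$-module of $\rb|_{G_{K_\infty}}$ is $\prod_\tau\cV_\tau/\fm$ with Frobenius
\[
\varphi_0\colon\cV_{\tau'}\to\cV_\tau,\qquad \sum c_mu^m\mapsto\sum\iota(c_m)u^{pm}.
\]
\end{lemma}
\begin{proof}
We may assume $\rb$ is induced from a character of an unramified extension. By \cite[\S\S6.1--6.2]{Bar} its $\varphi$-module has a basis $e_\theta$, indexed by the embeddings of the residue field of that extension, with $\varphi(e_{\theta\circ\varphi})\in\F^\times u^{r_\theta}e_\theta$. Define $\alpha_\theta\in\Z_{(p)}$ by $p\alpha_{\theta\circ\varphi}=\alpha_\theta+r_\theta$. By \emph{loc.\ cit.} the character equals $\omega_\theta^{-\alpha_\theta}$ on inertia. Frobenius permutes the vectors $u^{-\alpha_\theta}e_\theta$ up to constants, so we take those with $\theta|_k=\tau$ as a basis of $U_\tau/\fm$.
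\end{proof}

\section{Filtrations}\label{secfil}

In this section $D$ is an $n$-dimensional $\overline{\Q}_p$-vector space and $x$ is a coordinate on $\mathbb{P}^1$.

\subsection{Modifications of the trivial bundle}
Let $F$ be a decreasing $\Z$-filtration of $D$. Its \emph{type} is its multiset of jumps. To \emph{modify} $D\otimes\cO_{\mathbb{P}^1}$ along $F$, at a point with local parameter $z$, is to replace the lattice $D[[z]]$ by $\sum_jz^{-j}F^j[[z]]$.

\begin{proposition}\label{trivial}
Let $z_1,\dots,z_r\in\mathbb{P}^1$ be distinct, with $r\ge2$, and let $\nu_1,\dots,\nu_r\in\Z^n$ have total sum zero. The following are equivalent.
\begin{enumerate}
\item For some (equivalently, for general) filtrations $F_i$ of type $\nu_i$, the bundle $\cE$ obtained by modifying along $F_i$ at $z_i$ is trivial.
\item $\bigotimes_iV(\nu_i)$ has a non-zero invariant vector.
\end{enumerate}
\end{proposition}

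The proof is Schofield's dimension count \cite[\S5]{Sch} (compare \cite{Bel}), with a theorem of Eisenbud--Harris taking the place of genericity.

\begin{proof}
Choose an integer $m$ greater than all $|\nu_{i,j}|$. Let $Q$ be the dual of $H^0(\cO_{\mathbb{P}^1}(m\sum z_i)(-1))$, of dimension $rm$. Let $G_i^j\subset Q$ be the span of the first $j$ Laurent coefficients at $z_i$. Consider the star-shaped quiver with $r$ arms of length $2m$, directed towards the centre. It has a representation $V_0$ with centre $Q$ and arms $G_i^1\subset\dots\subset G_i^{2m}$, and a representation $W$ with centre $D$ and arms $F_i^{m}\subset\dots\subset F_i^{1-m}$. Call their dimension vectors $\alpha$ and $\beta$. By construction $\operatorname{Hom}(V_0,W)=H^0(\cE(-1))$, which vanishes exactly when $\cE$ is trivial. The Euler form is
\[
\langle\alpha,\beta\rangle=rmn-\sum_{i,j}(m-\nu_{i,j})=0 .
\]
So each $V\in\Rep(\alpha)$ defines a determinant $c^V$, a polynomial on $\Rep(\beta)$ which vanishes at $W$ if and only if $\operatorname{Hom}(V,W)\ne0$, or equivalently $\operatorname{Ext}^1(V,W)\neq0$. By \cite[Theorem 1]{DW} the $c^V$ span the semi-invariants of weight $\langle\alpha,\cdot\rangle$. This weight is $1$ at each vertex of each arm. By Borel--Weil, as in \cite[\S3]{DW}, these semi-invariants are the invariants in $\bigotimes V(\nu_i)^*$. This shows that (1) implies (2).

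Now let $\operatorname{Gr}(\alpha',V)$ denote the variety of subrepresentations of $V$ of dimension $\alpha'$. We claim that if $\operatorname{Gr}(\alpha',V_0)$ is non-empty, then it has dimension at most $\langle\alpha',\alpha-\alpha'\rangle$, and $\operatorname{Gr}(\alpha',V)$ is non-empty for general $V$. Map $\operatorname{Gr}(\alpha',V_0)$ to the Grassmannian of $Q$. The fibre over a subspace depends only on the Schubert cells, for the flags $G_i$, which contain it. The $G_i$ are osculating flags of a rational normal curve, so their Schubert varieties meet properly \cite[Theorem 2.3]{EH}. Hence cells which meet for the $G_i$ also meet for general flags, and in the same dimension. For general $V$ a non-empty $\operatorname{Gr}(\alpha',V)$ has dimension $\langle\alpha',\alpha-\alpha'\rangle$ by \cite[\S3]{Sch}. The claim follows.

Suppose (1) fails. Then for some $\gamma\ne0$ the variety of pairs $(W,s)$, with $s\colon V_0\to W$ of rank vector $\gamma$, dominates $\Rep(\beta)$. As $s$ can be scaled, its dimension exceeds $\dim\Rep(\beta)$. The pairs with a given kernel form a variety of dimension $\dim\Rep(\beta)+\langle\gamma,\beta\rangle$. Therefore
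\[
0<\langle\alpha-\gamma,\gamma\rangle+\langle\gamma,\beta\rangle=-\langle\alpha-\gamma,\beta-\gamma\rangle .
\]
A general $V$ has a subrepresentation $V'$ of dimension $\alpha-\gamma$, and a general $W$ has a quotient $W''$ of dimension $\beta-\gamma$. The inequality gives $\operatorname{Ext}^1(V',W'')\ne0$, and this group is a quotient of $\operatorname{Ext}^1(V,W)$. So every $c^V$ is zero and (2) fails.
\end{proof}

\subsection{Frames}\label{ssframes}
Fix $\tau$ and distinct points $c_\kappa\in\mathbb{G}_m$, for $\kappa\mid\tau$. Put $Q(x)=\prod(x-c_\kappa)$. Let $a,b\in\Z_{(p)}^n$ reduce to the same multiset $\Xi$ modulo $\Z$.

\begin{construction}\label{Et}
Choose filtrations $F_\kappa$ of type $\mu_\kappa$ and two bases $(\sigma_i)$, $(\sigma_i')$ of $D$. On $D\otimes\overline{\Q}_p(x)$ define
\[
\ord\Big(\sum f_i\sigma_i\Big)=\min(\ord_0f_i+a_i),\qquad \deg\Big(\sum f_i\sigma'_i\Big)=\max(\deg f_i+b_i).
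\]
These functions depend only on the flags $F_0$ and $F_\infty$ which they induce on $D$. For real $t\notin\Xi+\Z$ let $\cE_t$ be the following bundle. On $\mathbb{G}_m$ it is the modification along $F_\kappa$ at each $c_\kappa$. Its sections satisfy $\ord>t$ at $0$ and $\deg<t$ at $\infty$.
\end{construction}

\begin{lemma}\label{acyclic}
The flags can be chosen so that $H^*(\cE_t)=0$ for all $t$ if and only if $V(\fl{b+t})\subset V(\fl{a+t})\otimes\bigotimes V(\mu_\kappa)$ for all $t\in\mathbb{R}$. In that case general flags have this property.
\end{lemma}
\begin{proof}
The bundle $\cE_t(\infty)$ is a modification of type $\fl{a-t}$ at $0$, of type $\mu_\kappa$ at $c_\kappa$, and of type $-\fl{b-t}$ at $\infty$. It is trivial exactly when $H^*(\cE_t)=0$. Apply Proposition~\ref{trivial}. Only finitely many open conditions are involved, and the values $t\in\Xi+\Z$ give no further inclusions.
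\end{proof}

\begin{construction}\label{frame}
Suppose $H^*(\cE_t)=0$ for all $t$. Let $S_m$ be the space of sections over $\mathbb{G}_m$ with $\ord\ge m$ and $\deg\le m$. The vanishing for $t$ on either side of $m$ shows that $S_m$ maps isomorphically onto the $m$-th graded piece of $\ord$, and onto that of $\deg$. Also $S_{m+1}=xS_m$, and the module of sections over $\mathbb{G}_m$ is $\bigoplus_mS_m$. Let $U$ be graded with degrees $\Xi$. A \emph{frame} is a choice of isomorphisms $S_m\cong U_m\otimes\overline{\Q}_p$ compatible with multiplication by $x$. It identifies the sections over $\mathbb{G}_m$ with $\cV(U)$, in the variable $x$, and it takes $\ord$ and $\deg$ to the least and the greatest exponent.

Assume in addition that entries of $a$ which are congruent modulo $\Z$ are equal, and likewise for $b$. Write $a(m)$ and $b(m)$ for the entries congruent to $m$, and view $a$ and $b$ as endomorphisms of $U$. The operator $\nabla=1\otimes x\,d/dx$ has simple poles at the $c_\kappa$, with semi-simple residues of eigenvalues $-\mu_\kappa$. It acts on the $m$-th graded pieces of $\ord$ and $\deg$ by $m-a(m)$ and $m-b(m)$. Thus, in the frame,
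\[
\nabla=\partial-b+\theta/Q,
\]
where $\theta$ is a matrix with exponents in $[0,e)$ whose part of exponent zero is $Q(0)(b-a)$.
\end{construction}

\subsection{Integral frames}
Assume now that the $c_\kappa$ are units with distinct residues $\overline{c}_\kappa$. Let $X_\kappa$ be the variety of filtrations of type $\mu_\kappa$, and put $d=\sum\dim X_\kappa$. The next lemma is a case of the isotropy of the global nilpotent cone \cite{Lau,Gin}. We give the residue argument, since we need it in characteristic $p$.

\begin{lemma}\label{cone}
Let $\mathcal{N}$ be the variety of nilpotent matrices $\theta$ over $\overline{\F}_p$, with exponents in $(0,e)$, such that each fibre $\theta(\overline{c}_\kappa)$ preserves some filtration of type $\mu_\kappa$ and is zero on its graded pieces. Then $\dim\mathcal{N}\le d$.
\end{lemma}
\begin{proof}
The $e$ fibres determine $\theta$. So the tuples consisting of $\theta$ and such filtrations form a subvariety of $\prod T^*X_\kappa$. Let $L$ be the function field of one of its components. Choose a full flag of $\cV(U)\otimes L(x)$ which $\theta$ strictly lowers, and a basis $y$ adapted to it. Consider
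\[
\omega=\operatorname{tr}\big(\theta\,(d_Ly)\,y^{-1}\big)\frac{dx}{xQ(x)}\in\Omega_{L/\overline{\F}_p}\otimes_LL(x)\,dx,
\]
where $d_L$ differentiates coefficients. A strictly upper triangular matrix times an upper triangular one has trace zero, so $\omega$ does not depend on $y$.

At a point of $\mathbb{G}_m$ we can take $y$ to be a local basis. So $\omega$ is regular on $\mathbb{G}_m$ apart from simple poles at the $\overline{c}_\kappa$. At $0$ we can take $y$ orthogonal for the least exponent. Then $(d_Ly)y^{-1}$ has non-negative exponents while $\theta/Q$ has positive ones, so $\omega$ is regular at $0$. The same holds at $\infty$. At $\overline{c}_\kappa$ the Bruhat decomposition lets us take $y$ adapted also to the given filtration. The residue there is then a non-zero constant times the Liouville form of $T^*X_\kappa$. The residues sum to zero, so the component is isotropic for a symplectic form on $\prod T^*X_\kappa$.
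\end{proof}

\begin{proposition}\label{integral}
Suppose that $a$ and $b$ satisfy the condition of Lemma~\ref{acyclic} and the additional assumption of Construction~\ref{frame}. Then the flags and the frame can be chosen so that $\theta$ has coefficients in $\overline{\Z}_p$.
\end{proposition}
\begin{proof}
Let $\mathcal{T}$ be the constructible set of all $\theta$ which occur. The flags $F_0,F_\infty$ and the frame together depend on $n^2$ parameters, and the $F_\kappa$ on $d$ parameters. The matrix $\theta$ determines all these up to $\GL(D)$, because $D=\ker\nabla$. Thus $\dim\mathcal{T}\ge d$.

Suppose $\theta\in\mathcal{T}$ is not integral. Scale it to have norm one, and let $\overline{\theta}\neq 0$ be the reduction. We claim $\overline{\theta}\in\mathcal{N}$. Its part of exponent zero vanishes. Since $\nabla$ is conjugate to $\partial$, its powers are bounded for the Gauss norm at $|x|=1$. On $U$ the operator $\nabla^j$ equals $(\theta/Q)^j$ plus terms of norm less than $|\theta|^j$. Hence $\overline{\theta}$ is nilpotent. Finally, $\theta(c_\kappa)$ preserves a filtration of type $\mu_\kappa$ and acts on its graded pieces by integral scalars. This proves the claim.

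By Lemma~\ref{cone} there is an integral linear map $\Lambda$ to $\mathbb{A}^d$ whose reduction vanishes at no non-zero point of the cone $\mathcal{N}$. By the claim, $|\theta|\le\max(1,|\Lambda(\theta)|)$ on $\mathcal{T}$. The fibres of $\Lambda|_{\mathcal{T}}$ are bounded and constructible, hence finite. So $\Lambda(\mathcal{T})$ contains a Zariski dense open subset of $\mathbb{A}^d$, and therefore an integral point.
\end{proof}

\section{Breuil--Kisin modules}\label{secBK}

\subsection{Kisin's theory}
Let $D=\prod D_\tau$ be a filtered $\varphi$-module with coefficients in $E$, with Frobenius $\Phi\colon D_{\tau'}\to D_\tau$ and filtrations $F_\kappa$ of type $\mu_\kappa$. Let $\cM_\tau$ be the vector bundle on the open unit disc obtained from the constant bundle $D_\tau$ by modifying along $\Phi^j(F_\kappa)$ at the roots of $u^{p^j}=\pi_\kappa$, for all $j\ge0$ and $\kappa\mid\tau\circ\varphi^j$. There are Frobenius maps $\varphi\colon\cM_{\tau'}\to\cM_\tau$ and a meromorphic connection $\nabla=1\otimes\partial$.

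As usual, identify $u$ with $[\pi^\flat]\in A_{\inf}\subset W(C^\flat)$. Let $\varepsilon$ be a compatible system of primitive $p$-power roots of unity. Put $\bt=\log[\varepsilon]$ and $\eta=\varphi^{-1}([\varepsilon]-1)$.

\begin{theorem}[Kisin]\label{kisin}
\leavevmode
\begin{enumerate}
\item If $\cM$ is isomorphic near the boundary of the disc to an overconvergent \'etale $\varphi$-module $M$, then $D=D_{\mathrm{crys}}(V)$ for a crystalline $V$, and $M\otimes\cO_{\cE}$ is the $\varphi$-module of a $G_{K_\infty}$-stable lattice in $V$.
\item Let $T$ be a $G_K$-stable lattice in a crystalline $V$ with $D=D_{\mathrm{crys}}(V)$. Then $\cM$ descends to a Breuil--Kisin module $\fM$ of height at most $h$, with
\[
\eta^h\,T\otimes A_{\inf}\subset\fM\otimes A_{\inf}\subset T\otimes A_{\inf}.
\]
The resulting image of $D$ in $T\otimes B^+_{\mathrm{crys}}$ is fixed by $G_K$.
\end{enumerate}
\end{theorem}
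\begin{proof}
See \cite[1.3.8, 1.3.15, 2.1.5]{Kis}, together with the uniqueness of \'etale descent \cite[6.3.3]{Ked}. For the inclusions see \cite[3.2.2]{Liu07}.
\end{proof}

\subsection{A bound for the connection}
From here until the end of Section~\ref{sechor} we fix $T$ as in (2). After enlarging $E$ and changing the lattice, we may assume that its reduction $\rb$ is semi-simple. Let $N$ be a common denominator of the exponents, prime to $p$.

\begin{notation}
For each $\tau$, the ring $W(C^\flat)\otimes_{W(k),\tau}\cO$ is a finite product of rings of ramified Witt vectors. Each factor has multiplicative Gauss valuations, normalised so that $u$ has valuation $r$. Let $v_r$ be the minimum of these over the factors and over coordinates in a basis of $T$. It is invariant under $G_K$. We have $v_r(\varphi(x))=v_{pr}(x)$, and $v_r(fx)=w_r(f)+v_r(x)$ when $f$ is a function of $u^{1/N}$. For $x\in T\otimes W(C^\flat)$ the function $r\mapsto v_r(x)$ is concave, and
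\begin{equation}\label{concave}
v_{r'}(x)\ge(r'/r)\,v_r(x)\qquad(r'\le r).
\end{equation}
Finally $v_r(\eta)=er/(p-1)$ for $r\le P$, and $v_r(\bt)=\min_{j\in\Z}\big(p^{j+1}er/(p-1)-j\big)$.
\end{notation}

The first step in the next proof is an estimate of Dwork--Robba type \cite{DR}.

\begin{lemma}\label{DR}
Let $r$ be rational with $v_r(\bt)\ge1/2$. Let $x$ be a section of the constant bundle $D_\tau$ on the circle $v(u)=r$, with $u^{1/N}$ adjoined. Then
\[
v_r(\nabla^jx)\ge v_r(x)-(n-1)v_r(\bt)\qquad\text{for all }j\ge0 .
\]
\end{lemma}
\begin{proof}
Let $R$ be the valuation ring of the completed function field of the circle. The $\nabla^jx$ are bounded, so they span a free $R$-module of rank at most $n$. Modulo the maximal ideal, the spans of $x,\dots,\nabla^ix$ increase strictly until they are $\nabla$-stable. So this module is generated by $x,\dots,\nabla^{n-1}x$. Hence $m=\min_jv_r(\nabla^jx)$ is attained at some $i<n$.

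As $p$ is odd, wild inertia contains an element $\sigma$ which fixes $\varepsilon$ and has $\sigma(\pi^\flat)=\varepsilon\pi^\flat$ \cite[Lemma 5.1.2]{Liu08}. Since $\sigma$ fixes $D$,
\[
\sigma^s(x)=\sum_{j\geq0}s^j\,\bt^j\nabla^j(x)/j!\qquad(s=0,\dots,p-1).
\]
The Vandermonde matrix $(s^j)_{0\le s,j<p}$ is invertible over $\Z_p$. Solving for the term $j=i$ gives
\[
m+i\,v_r(\bt)\ge\min\Big(v_r(x),\ m+p\big(v_r(\bt)-\tfrac1{p-1}\big)\Big).
\]
The second entry on the right is greater than the left side. So $m+i\,v_r(\bt)\ge v_r(x)$.
\end{proof}

\subsection{Overconvergent bases}
We improve convergence by iterating $\psi$, as in the theory of $(\varphi,\Gamma)$-modules \cite{CC}.

\begin{proposition}\label{basis}
The identification of Lemma~\ref{modp} lifts to an identification $\fM_\tau\otimes\cO_{\cE}=\cV_\tau$ which converges, and identifies $\cM_\tau$ with $\cV_\tau$, on $0<v(u)\le3P/4$. It has the following properties.
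\begin{enumerate}
\item $w_r-n\le v_r\le w_r+n(n-1)$ on $\cV_\tau$, for $r\le3P/4$.
\item Frobenius is $A_\tau\varphi_0$, with $A_\tau\equiv1$ modulo $\fm$ and $w_r(A_\tau^{\pm1})\ge-n^2$ for $r\le3/(4e)$.
\item $\nabla=\partial+B_\tau$ with $w_r(B_\tau)\ge-2n^2$ for $P/4\le r\le3P/4$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $R=4P/5$. Let $M_\tau$ be the base change of $\fM_\tau$ to the ring of elements of $\cO_{\cE}[u^{1/N}]$ which converge on $0<v(u)\le R$. Since $R/p<1/e$, each $x\in M_\tau$ is uniquely of the form $\sum_{i=0}^{p-1}u^{i/N}\varphi(x_i)$ with $x_i\in M_{\tau'}$. Set $\psi(x)=x_0$.

On the circle $v(u)=R/p$ the bundle $\cM_\tau$ is constant, and $\varphi\psi$ discards the powers of $u^{1/N}$ which are prime to $p$. So $\varphi\psi$ is the limit of the operators $(1-\nabla^{p-1})^{p^j}$. Lemma~\ref{DR} and \eqref{concave} give
\begin{equation}\label{psibound}
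v_R(\psi x)=v_{R/p}(\varphi\psi x)\ge\frac{v_R(x)}{p}-\frac{4p(n-1)}{5(p-1)} .
\end{equation}
Modulo $\fm$ the map $\psi$ restricts to $\iota^{-1}$ on $U_\tau/\fm$. Given a basis vector of $U_\tau/\fm$ of degree $\xi$, apply $\iota^j$, lift the result to $u^{-p^j\xi}\fM[1/u]$, and apply $\psi^j$. For large $j$, \eqref{psibound} shows that this gives a lift with $v_R\ge-n$. These lifts define the identification. Let $\Omega$ be their matrix in a basis of $T$. By \eqref{concave} we have $v_r(\Omega)\ge-n$ for $r\le R$.

Write $\det\Omega=fz$, where $z$ is a generator of $\det\fM_\tau$ multiplied by the power of $u$ which makes its reduction a unit of $\cO_{C^\flat}$. The generator divides $\eta^{nh}$, whose valuation is linear in $r\le P$. By concavity the valuation of the generator is linear too, on each factor. So $v_r(z)=0$ for $r\le P$.

Since $U_\tau/\fm$ is spanned by a basis of $T/\fm\otimes\overline{k}$, the series $f\in\cO_{\cE}$ reduces to a unit of $\F[[u]]$. Also $w_R(f)\ge-n^2$. For $j\ge1$ and $r\le3P/4$, the term of $f$ in $u^{-j}$ therefore has $w_r\ge j(R-r)-n^2>0$. So $f$ is invertible on $0<v(u)\le3P/4$, with $w_r(f)=0$. Thus our lifts are a basis there, and $v_r(\Omega^{-1})\ge-n(n-1)$. This proves (1).

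Part (2) follows from (1) and the identity $v_r\circ\varphi=v_{pr}$. Part (3) follows from (1) and Lemma~\ref{DR}, since $1<v_r(\bt)<2$ in this range.
\end{proof}

\begin{lemma}\label{tail}
Let $\sigma\in D_\tau\subset\cV_\tau$. The terms of $\sigma$ whose exponents have absolute value at least $ep^{2\ell}$ satisfy $w_{P/2}\ge w_{P/2}(\sigma)+g$.
\end{lemma}
\begin{proof}
Choose bases of the $\fM_\tau$, with Frobenius matrices $X_\tau$. Let $H_\tau$ be the matrix of the basis of $D_\tau$ with $H_\tau(0)=1$. Then $H_\tau=X_\tau\varphi(H_{\tau'})X_\tau(0)^{-1}$, and $p^hX_\tau(0)^{-1}$ is integral. By induction, the coefficient of $u^j$ in $H_\tau$ has valuation at least $-h(1+\log_pj)\ge-2h\sqrt{j}$. For $r>1/e$ this gives $w_r(H_\tau)\ge-eh^2$. As $\det H_\tau$ has no zeros on $v(u)>1/e$, we also get $w_r(H_\tau^{-1})\ge-(n-1)eh^2$.

Combining this with Theorem~\ref{kisin}(2) and Proposition~\ref{basis}(1), we see that $w_r(\sigma)$ varies by at most $neh^2+h+n^2$ for $r\in[P/4,3P/4]$. The terms in question therefore have valuation exceeding $w_{P/2}(\sigma)$ by at least $p^{2\ell+1}/4-neh^2-h-n^2\ge g$.
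\end{proof}

\section{Horizontal sections}\label{sechor}

\subsection{Clusters}
Fix $\tau$ and write $w=w_{P/2}$. A \emph{cluster} is a maximal subset of $\Xi_\tau+\Z$ whose consecutive elements differ by less than $\delta$. Since $n\delta<1$, a cluster has at most $n$ elements, counted with multiplicity, and has diameter less than $n\delta$. Let $\cV_J$ be the finite-dimensional space of series with exponents in the cluster $J$.

\begin{proposition}\label{monomial}
There are a lift $a_\tau$ of $\Xi_\tau$, a basis $(\sigma_i)$ of $D_\tau$, and series $x_i$ with exponents in the cluster of $a_{\tau,i}$, such that on the circle $v(u)=P/2$
\[
\sigma_i=(1+Z)x_i,\qquad w(Z)\ge\tfrac52n^3\ell .
\]
The determinant of the $x_i$ is a monomial of exponent $\sum_ia_{\tau,i}$. If $a_\tau$ is far from the walls, we can take $x_i\in u^{a_{\tau,i}}U_\tau$.
\end{proposition}
\begin{proof}
Put $C=4n^3\ell$. Let $\nabla_J$ be the endomorphism of $\cV_J$ given by applying $\nabla$ and projecting back. Then $w(\nabla_J)\ge-2n^2$. The difference $\nabla-\bigoplus\nabla_J$ involves only terms of $B_\tau$ with exponents of absolute value at least $\delta$. By Proposition~\ref{basis}(3) it has valuation at least
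\[
C'=\delta P/4-2n^2\ge\tfrac{21}{2}n^3\ell .
\]
After enlarging $E$, choose an orthogonal basis of $\cV_J$ whose non-zero images under $\nabla_J$ are orthogonal. Let $K_J$ be the span of those basis vectors $y$ with $w(\nabla_Jy)\ge w(y)+C$. We use only the clusters which meet $[-ep^{2\ell},ep^{2\ell}]$, and set $K_J=0$ for the others.

Multiplication by $u^{-j}$ takes $\cV_{J+j}$ to $\cV_J$, and $\nabla_{J+j}$ to $\nabla_J+j$. Take $y_j\in u^{-j}K_{J+j}$ for at most $n+1$ values of $j$, not all zero. We claim that
\begin{equation}\label{indep}
w\Big(\sum y_j\Big)\le\min w(y_j)+C .
\end{equation}
Let the minimum be attained at $i$, and apply $\prod_{j\ne i}(\nabla_J+j)$ to the sum. The result is $\prod_{j\neq i}(j-i)\,y_i$, up to terms of valuation at least $w(y_i)+C-2n^2(n-1)$. As $|j-i|<p^{2\ell+1}$, the main term has valuation at most $w(y_i)+2n\ell$, and so it dominates. The operator lowers valuations by at most $2n^3$, which gives \eqref{indep}. In particular $\sum_j\dim K_{J+j}\le\dim\cV_J$, and so $\bigoplus_JK_J$ has dimension at most $n$.

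Let $\sigma=\sum\sigma_J\in D_\tau$. Since $\nabla\sigma=0$ we have $w(\nabla_J\sigma_J)\ge w(\sigma)+C'$. Together with Lemma~\ref{tail}, this shows that the projection $x$ of $\sigma$ to $\bigoplus K_J$ satisfies $w(\sigma-x)\ge w(\sigma)+C'-C$. The projection is therefore injective on $D_\tau$. So it is bijective, and $\sum_j\dim K_{J+j}=\dim\cV_J$ for every $J$.

Hence we can choose a lift $a_\tau$ with exactly $\dim K_J$ entries in each cluster $J$. Let the $x_i$ run through orthogonal bases of the $K_J$, and let $\sigma_i$ project to $x_i$. By \eqref{indep}, $w(\sum f_ix_i)\le\min w(f_ix_i)+C$ for all functions $f_i$. So the $x_i$ are a basis, and $w(Z)\ge C'-2C$. Up to powers of $u$ they form bases of the spaces $\cV_J$, which gives the determinant.

Suppose $K_{J+j}\ne0$ for two values of $j$. Then two consecutive elements of $J$ have been translated by different integers, so $a_\tau$ is not far from the walls. Thus if $a_\tau$ is far from the walls, each $K_J$ is $0$ or $\cV_J$, and we can use monomial bases.
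\end{proof}

\subsection{Bundles on the projective line}
Consider the annulus $r_0\le v(u)\le r_1$, where $r_1=P/2$ and $r_0=r_1/p$. On it, $\cV_\tau$ is the modification of $D_\tau$ at the points $\pi_\kappa$ only. Apply Proposition~\ref{monomial} to $\tau$ and to $\tau'$, and apply Frobenius to the second basis. We obtain two bases of $D_\tau$:
\begin{equation}\label{twobases}
\sigma_i=(1+Z)x_i\ \text{ on }v(u)=r_1,\qquad\sigma_i'=A(1+Z')x_i'\ \text{ on }v(u)=r_0 .
\end{equation}
Here $A=A_\tau$ satisfies $w_{r_0}(A^{\pm1})\ge-c$ with $c=n^2$. Both $w_{r_1}(Z)$ and $w_{r_0}(Z')$ are at least $\zeta=\frac52n^3\ell$, and $\zeta>2c$.

Since $A\equiv1$, successive approximation modulo powers of $\fm$ gives a factorisation $A=A_+A_-$ over $\cO_{\cE}$. Both factors are $\equiv1$, the exponents of $A_+$ are non-negative, and those of $A_--1$ are negative. Then $w_r(A_+^{\pm1})\ge0$ for all $r>0$, and so $w_{r_0}(A_-^{\pm1})\ge-c$.

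\begin{construction}\label{bundle}
Let $\cE$ be the bundle on $\mathbb{G}_m$ obtained by modifying $D_\tau$ along $F_\kappa$ at each $\pi_\kappa$. Write a section as $f=\sum f_i\sigma_i=\sum f_i'\sigma_i'$. Let $\ord f$ be the least exponent in the expansion of $\sum f_ix_i$ at $0$. Let $\deg f$ be the greatest exponent in the expansion of $\sum f_i'x_i'$ at $\infty$. For $t\notin\Xi_\tau+\Z$, extend $\cE$ to a bundle $\cE_t$ on $\mathbb{P}^1$ by the conditions $\ord>t$ and $\deg<t$.
\end{construction}

\begin{lemma}\label{estimate}
Let $m\in\mathbb{R}$, and let $f$ be a non-zero section of $\cE$ with $\ord f\ge m\geq\deg f$. Put $s=A_+^{-1}f\in\cV_\tau$ and let $s_m$ be its part of exponent $m$. Then
\[
w_{r_0}(s-s_m)\ge w_{r_0}(s_m)+\zeta-2c .
\]
In particular $m\in\Xi_\tau+\Z$.
\end{lemma}
\begin{proof}
The series $s$ converges on the whole annulus. Put $W_j=w_{r_j}-r_jm$ for $j=0,1$, and $W=\min(W_0,W_1)$. Then $W=W_1$ on series with exponents at most $m$, and $W=W_0$ on series with exponents at least $m$.

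The expansion of $\sum f_ix_i$ at $0$ converges on $v(u)=r_1$, where $s=A_+^{-1}(1+Z)\sum f_ix_i$. The part $s_{<m}$ arises only from $Z$. So $W(s_{<m})\ge W_1(s)+\zeta$.

On $v(u)=r_0$ we have $s=A_-(1+Z')\sum f_i'x_i'$, and $s_{>m}$ arises only from $Z'$. So $W(s_{>m})\ge W_0(s)+\zeta-2c$.

Thus $W(s-s_m)\ge W(s)+\zeta-2c$. It follows that $W(s)=W(s_m)=W_0(s_m)$, which gives the lemma.
\end{proof}

\begin{proposition}\label{nocoh}
We have $p\sum_ia_{\tau',i}=\sum_ia_{\tau,i}+\sum_{\kappa\mid\tau}\sum_i\mu_{\kappa,i}$, and $H^*(\cE_t)=0$ for all $t$.
\end{proposition}
\begin{proof}
The determinant of $(\sigma_i)$ has $\sum\mu_{\kappa,i}$ zeros in the annulus. So its dominant exponent on $v(u)=r_0$ exceeds that on $v(u)=r_1$ by this number. The function $\det A$ is invertible on $0<v(u)\le r_0$ and is $\equiv1$, so its dominant exponent is $0$. The identity now follows from \eqref{twobases}. It says that $\cE_t$ has degree $-n$, so $\chi(\cE_t)=0$. By Lemma~\ref{estimate}, $H^0(\cE_t)=0$.
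\end{proof}

\section{Crystalline representations}\label{secmain}

\subsection{Proof of Theorem~\ref{thmA}}
Take $a$ from Proposition~\ref{monomial} and put $b=pa_{\tau'}$. If $a_\tau$ and $a_{\tau'}$ are far from the walls, then $x_i$ and $x_i'$ are monomials of exponents $a_{\tau,i}$ and $b_i$. In that case Construction~\ref{bundle} is an instance of Construction~\ref{Et}. So (2) follows from Proposition~\ref{nocoh} and Lemma~\ref{acyclic}.

It remains to prove the inequality in (1). In general the exponents of $x_i$ are within $1$ of $a_{\tau,i}$, and those of $x_i'$ are within $ng$ of $b_i$. For dimension reasons the span of $\sigma_1',\dots,\sigma_i'$ contains a non-zero $\sigma\in F_\kappa^{\mu_{\kappa,i}}$. Then $f=(u-\pi_\kappa)^{-\mu_{\kappa,i}}\sigma$ is a section of $\cE$ with
\[
\ord f\ge a_{\tau,1}-1,\qquad\deg f\le b_i-\mu_{\kappa,i}+ng .
\]
As no $\cE_t$ has a non-zero section, $\ord f\le\deg f$. So $pa_{\tau',i}\ge\mu_{\kappa,i}+a_{\tau,1}-ng-1$. Applying this to the smallest entry of $a$ shows that all entries are at least $-1$. The inequality follows.\qed

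\subsection{Proof of Theorem~\ref{thmB}}
Put $b_\tau=pa_{\tau'}$. Apply Weyl's inequalities to $(\mathrm{LR}_\tau)$ and integrate over $t\in[0,1]$. This gives
\begin{equation}\label{weyl}
\mu_{\kappa,i}+a_{\tau,1}\le b_{\tau,i}\le a_{\tau,n}+eh .
\end{equation}
So all entries of the $a_\tau$ and $b_\tau$ lie in $[0,2eh]$. Congruent entries of $a_\tau$ are equal, because $a_\tau$ is far from the walls. The same holds for $b_\tau$, since $p$ is invertible on $\Z_{(p)}/\Z$.

Choose $\varpi$ with $v(\varpi)=1/e$, along with the roots of it which we need, and put $u=\varpi x$. As $p\nmid e$, the units $c_\kappa=\pi_\kappa/\varpi$ for $\kappa\mid\tau$ have distinct residues. Proposition~\ref{integral} gives a connection $\nabla$ on $\cV_\tau$ whose expansions at $x=0$ and $x=\infty$ are integral. Let $D_\tau$ be its kernel, with the filtrations $F_\kappa$. An element of $D_\tau$ is a finite sum $\sum c_mx^m$ with $m\in[0,2eh]$.

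\emph{The expansion at $0$.} The equation $\nabla\sigma=0$ expresses $(m-a_\tau(m))c_m$ as an integral combination of the $c_{m'}$ with $m'<m$. So $\sigma$ is determined by the $c_m$ with $m=a_\tau(m)$. These can be prescribed freely, since $\dim D_\tau=n$. Prescribe an integral vector at one such exponent $m_0$, and zero at the others.

A non-zero integer $m-a_\tau(m)$ in our range has valuation at most $\ell$. It occurs only when $m-m_0\ge\delta$, because $a_\tau$ is far from the walls. Among the exponents up to $m_0+\Delta$, it is divisible by $p$ at most $n(1+\Delta/p)$ times. Hence $v(c_{m_0+\Delta})\ge-2n\ell\Delta/\delta$. On the circle $v(u)=r_1=P/2$ we have $v(x)>P/4>2n\ell/\delta$. Thus
\[
D_\tau=H_{0,\tau}\,u^{a_\tau}(U_\tau\otimes E)\qquad\text{with }w_{r_1}(H_{0,\tau}-1)>0 .
\]

\emph{The expansion at $\infty$.} Argue in the same way with decreasing exponents and the integers $m-b_\tau(m)$. If such an integer is non-zero and divisible by $p$, then $m_0-m\ge g$, because $a_{\tau'}$ is far from the walls. Hence $v(c_{m_0-\Delta})\ge-2n\ell\Delta/g$. On the circle $v(u)=r_0=1/(2e)$ we have $-v(x)=1/(2e)>2n\ell/g$. Thus
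\[
D_\tau=H_{\infty,\tau}\,u^{b_\tau}(U_\tau\otimes E)\qquad\text{with }w_{r_0}(H_{\infty,\tau}-1)>0 .
\]

\emph{Gluing.} On $v(u)=r_0$ put $A_\tau=H_{\infty,\tau}\,\varphi_0(H_{0,\tau'})^{-1}$. Then $w_{r_0}(A_\tau-1)>0$, and $\Phi=A_\tau\varphi_0$ maps $D_{\tau'}$ isomorphically onto $D_\tau$. So $D$ is a filtered $\varphi$-module of type $\mu$. Its bundle $\cM_\tau$ equals $\cV_\tau$ on $r_0\le v(u)\le r_1$, with Frobenius $A_\tau\varphi_0$.

Factor $A_\tau=A_{+,\tau}A_{-,\tau}$, where $A_{+,\tau}-1$ has positive exponents, $A_{-,\tau}-1$ has non-positive exponents, and both have $w_{r_0}>0$. Changing basis by the $A_{+,\tau}$ replaces $A_\tau$ by $A_{-,\tau}\varphi_0(A_{+,\tau'})$. On matrices with positive exponents, $\varphi_0$ increases $w_{r_0}$ by at least a fixed positive amount. So this process converges when repeated, and we may assume that the $A_\tau$ have no positive exponents.

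Now $A_\tau$ converges and is invertible on $0<v(u)\le r_0$, has coefficients in $\cO$, and is $\equiv1$ modulo $\fm$. Thus $(\cV,A\varphi_0)$ is an overconvergent \'etale $\varphi$-module lifting that of Lemma~\ref{modp}. Using Frobenius, its identification with $\cM$ extends to $0<v(u)\le r_1$.

By Theorem~\ref{kisin}(1) there is a crystalline $V$ of weights $\mu$ with a $G_{K_\infty}$-stable lattice reducing to $\rb|_{G_{K_\infty}}$. Semi-simple representations are tame, and $K_\infty/K$ is totally wildly ramified. So the semi-simplified reduction of $V$ is $\rb$. After enlarging $E$, some $G_K$-stable lattice in $V$ has reduction $\rb$.\qed

\subsection{Proof of Corollary~\ref{corC}}
In case (2) every lift of the exponents is far from the walls, so Theorems~\ref{thmA} and~\ref{thmB} apply.

In case (1) it suffices to show that a lift satisfying Theorem~\ref{thmA}(1) is far from the walls. Indeed, by \eqref{weyl} and a comparison of central characters, this includes every lift which satisfies all the $(\mathrm{LR}_\tau)$. For such a lift $\sum_ia_{\tau,i}\le nh/(p-1)$. The numbers $pa_{\tau',i}-\mu_{\kappa,i}$ have sum $\sum_ia_{\tau,i}$ and are all at least $-2ng$. So any two of them differ by at most $nh/(p-1)+2n^2g$. Hence $p(a_{\tau',i}-a_{\tau',j})$ is at distance at least $g$ from the non-zero multiples of $p$.\qed

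\subsection{Two examples}

\begin{proposition}\label{BGKexample}
Let $K=\Q_p$, $x=\fl{5p/4}$ and $y=\fl{p/2}$, and let $\mu=(0,0,0,y,x)$. For large $p$ there is a semi-simple $\rb$ which has an inertial weight $\lambda\uparrow\mu$, but no crystalline lift with weights $\mu$.
\end{proposition}
\begin{proof}
Here we do not keep entries in increasing order. Let $\lambda=(p,y,x-p,0,0)$. It lies below $\mu$ and is obtained from it by the affine reflection $(x,0)\mapsto(p,x-p)$, so $\lambda\uparrow\mu$. Let $s=(2\,4)(3\,5)$, and define $\alpha\in\Z_{(p)}^5$ by $p\alpha_i=\lambda_i+\alpha_{s(i)}$. Take $\rb$ with exponents $\alpha$ modulo $\Z$.

Suppose $\rb$ has a lift. By Corollary~\ref{corC}(1), some lift $a$ of the exponents satisfies $(\mathrm{LR}_\tau)$. By the proof of that corollary, $a=\mu/p+O(1/p)$. Since $\alpha=(1,\frac12,\frac14,0,0)+O(1/p)$, this forces
\[
a=(\alpha_1-1,\alpha_2,\alpha_3+1,\alpha_4,\alpha_5),\qquad pa=(\alpha_1,\,y+\alpha_4,\,x+\alpha_5,\,\alpha_2,\,\alpha_3).
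\]
For $t=7/8$ the condition reads $V(x,y,1,1,1)\subset V(2,1,0,0,0)\otimes V(x,y,0,0,0)$. This contradicts the Littlewood--Richardson rule, as the skew diagram is a single column.
\end{proof}

\begin{proposition}\label{wallexample}
Let $K/\Q_p$ be unramified of degree $3$, with embeddings $\tau_j=\tau_0\circ\varphi^j$. Let
\[
\mu_0=(0,\fl{5p/4}),\qquad\mu_1=(0,p),\qquad\mu_2=(0,0).
\]
For large $p$ there is a semi-simple $\rb$ with no crystalline lift of weights $\mu$, although a lift of its exponents satisfies $(\mathrm{LR}_\tau)$ for all $\tau$.
\end{proposition}
\begin{proof}
Define $a_0,a_1,a_2\in\Z_{(p)}^2$ by
\[
pa_1=a_0+\mu_0,\qquad pa_2=(a_{1,2}-1,\ a_{1,1}+p+1),\qquad pa_0=a_2 .
\]
Then $a_0=O(1/p)$ and $a_1=(\alpha,\beta+1)$, where $\alpha=O(1/p)$ and $\beta=\frac14+O(1/p)$. Take $\rb$ with these exponents. The conditions at $\tau_0$ and $\tau_2$ are clear. Up to twist, those at $\tau_1$ are $V(0,p+1)\subset V(0,1)\otimes V(0,p)$ and $V(1,p+1)\subset V(0,2)\otimes V(0,p)$, and both hold.

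Suppose there is a lift, and take $\pi=p$ and $\ell=2$. Theorem~\ref{thmA}(1) determines the lift of the exponents in Proposition~\ref{monomial} up to $O(1/p)$. So it equals $a_0$ at $\tau_0$ and $a_1$ at $\tau_1$. Both are far from the walls.

We repeat the argument of Section~\ref{sechor} at $\tau_1$, with $\varphi^2$ in place of $\varphi$ and $r_0=r_1/p^2$. This is possible because $\mu_2=0$, so that the annulus still contains only the modification at $p$. Now $A=A_{\tau_1}\varphi_0(A_{\tau_2})$, $c=8$ and $\zeta=40$. The $x_i$ are monomials of exponents $\alpha$ and $\beta+1$, and the $x_i'$ are monomials of exponents $\beta$ and $\alpha+p+1$.

By Proposition~\ref{nocoh} and Construction~\ref{frame}, $\cE$ has a basis $f_\alpha,f_\beta$ with $\ord f_m=\deg f_m=m$. Elements of $D_{\tau_1}$ have the form $Rf_\alpha+Sf_\beta$, where $R$ and $S$ are polynomials of degrees at most $p+1$ and $p$. For $\sigma_1'$ both are constant. For a non-zero $\sigma$ in the Hodge line both are divisible by $(u-p)^p$. So $\sigma$ is not a multiple of $\sigma_1'$, and after scaling it has $R=(u-p)^p(u+C)$.

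The section $\sigma_2$ has $\ord=\beta+1$, so its first coordinate is divisible by $u^2$. It is a combination of $\sigma$ and $\sigma_1'$ in which $\sigma$ occurs. Hence $R$ has no linear term, which means $C=1$. So the first coordinate of $\sigma_2'$ is
\[
R'=C'(u-p)^p(u+1)+C''
\]
for some constants $C',C''$.

By Lemma~\ref{estimate} we can scale the $f_m$ so that $A_+^{-1}f_m$ is $u^m$ times a basis vector of $U_{\tau_1}$, up to a relative error with $w_{r_0}\ge24$. Compare this with $A_+^{-1}\sigma_2'=A_-(1+Z')x_2'$. After rescaling $\sigma_2'$, we find that $u^{-p-1}R'$ differs from a diagonal entry of $A_-$ by a series with $w_{r_0}\ge16$. As $A_-\equiv1$, this gives $C'\equiv1$ and $C'(1-p^2)\equiv0$ modulo $\fm$, a contradiction.
\end{proof}

\end{document}
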